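\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\mi}{\mathbf{i}}
\newcommand{\e}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\bf Growth of Sobolev norms from arbitrarily small data for the Benjamin--Bona--Mahony equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} KAM theory for normal frequencies with a finite limit point gives many small, linearly stable, quasi-periodic solutions of the periodic Benjamin--Bona--Mahony equation. We show that the same equation has a forward energy cascade. On a circle of any length and for every $s>2$, there are smooth solutions whose $H^s$ norm is arbitrarily small initially and arbitrarily large later. No potential or forcing is added, and the linear frequencies may be rationally independent.

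\tableofcontents

\section{Statement of the main result}

We ask whether all small solutions of a Hamiltonian PDE on a compact domain stay small in high Sobolev norms, as the KAM solutions do. The equation is the Benjamin--Bona--Mahony (BBM) equation \cite{BBM}
\begin{equation}\label{bbm}
u_t-u_{xxt}+u_x+uu_x=0,\qquad u(t,x+2\pi/\tau)=u(t,x),\qquad \tau>0,
\end{equation}
for real $u$ of zero mean. Write $u=\sum_{n\ne0}u_ne^{\mi\tau nx}$ and $\|u\|_{H^s}^2=\sum|n|^{2s}|u_n|^2$, and let $\la\cdot\ra$ be the mean in $x$. Then \eqref{bbm} is the Hamiltonian system
\begin{equation}\label{ham}
\mi\dot u_n=\lambda_n\frac{\partial H}{\partial u_{-n}},\qquad H=\Big\la\frac{u^2}2+\frac{u^3}6\Big\ra,\qquad \lambda_n=\frac{\tau n}{1+\tau^2n^2}.
\end{equation}
Smooth solutions are global and conserve $\la u^2+u_x^2\ra$, so the origin is stable in $H^1$.

The frequencies $\lambda_n$ accumulate at $0$. Yuan \cite{Y} built a KAM theory for this situation and obtained linearly stable quasi-periodic solutions of \eqref{bbm} for transcendental $\tau$; see also \cite{SY}. The last section of \cite{Y} turns to the long time behavior of the other small solutions. For these, polynomial upper bounds on the Sobolev norms are known \cite{GLT}. To our knowledge it was not known whether any growth occurs.

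The general problem was put forward by Bourgain \cite{B2}, who had found growth for modified equations \cite{B1}. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} proved arbitrarily large growth from small data for the cubic Schr\"odinger equation on $\mathbb T^2$; see \cite{GK} for time bounds and \cite{C2} for unbounded orbits. On the circle, growth is known for the half-wave equation, by way of the integrable Szeg\H o equation \cite{GG,C1}, and for nonlinearities designed to produce it \cite{Gi}. It is also known for some quasilinear equations, including water waves with a resonant vorticity, where a transport term drives the cascade \cite{MM,LMMT}. These works use exact resonances of the linear frequencies or an unbounded nonlinearity. BBM need not have either: its nonlinearity is smoothing, and for transcendental $\tau$ the $\lambda_n$, $n>0$, are linearly independent over $\mathbb Q$.

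\begin{thm}\label{main}
Let $\tau>0$ and $s>2$. For all $\delta>0$ and $\mathcal K>0$ there are a solution $u$ of \eqref{bbm}, whose initial value is a real trigonometric polynomial of zero mean, and a time $t_1>0$ such that
\[
\|u(0)\|_{H^s}<\delta,\qquad \|u(t_1)\|_{H^s}>\mathcal K .
\]
\end{thm}

\begin{Corollary}\label{cor1}
Every constant solution $u\equiv c$, $c\ne-1$, of the BBM equation is Lyapunov unstable in $H^s$ for every $s>2$.
\end{Corollary}

\begin{Corollary}\label{cor2}
Let $s>2$. No conserved functional of \eqref{bbm}, local or not, can be bounded near $0$ in $H^s$ and tend to $+\infty$ with $\|u\|_{H^s}$.
\end{Corollary}

As in \cite{CKSTT}, the solution follows a finite dimensional model. The model comes from the accumulation of the frequencies, in three steps.

\begin{itemize}
\item We excite many \emph{tangential} modes $p_m$ of size $a\gg1$. By the Davenport--Heilbronn method \cite{DH}, they can be chosen so that $N$ integer combinations of their frequencies are smaller than the nonlinear frequency shifts. As in \cite{KP,Y}, the amplitudes then serve as parameters, and we use them to tune these combinations to prescribed tiny values. Each combination produces a weak, slowly moving pattern in $u$. A resonant pair of modes creates a stationary pattern in \cite{LMMT}; our patterns are of high order and act in a different way.

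\item BBM has no three-wave resonance, but at wave numbers $j\gg a$ the mismatch of a triad is only $O(1/j)$, and a slow pattern can compensate it. In optics this is called quasi-phase matching \cite{ABDP}. We obtain a resonant \emph{ladder} $j_0\to j_1\to\dots\to j_N$, $j_{i+1}\approx j_i+j$, fed by the mode $j$. With the couplings of perfect state transfer \cite{CDEL}, the motion on the ladder is explicit.

\item The transfer is far slower than the nonlinear time scale of the tangential modes. A normal form of high but finite order around their approximate torus keeps all other modes negligible during that time.
\end{itemize}

\section{Choice of the tangential sites}

We use the following constants. The integer $N\ge1$ and $\beta_0>0$ are arbitrary until Section \ref{s:proof}.
\begin{itemize}
\item $\sigma=100+s$ and $\mu=\frac14\min(1,s-2)$.
\item $q\ge3$ is a large integer depending only on $s$, for which Lemma \ref{DH} holds with $\vartheta=2\sigma+1$; and $r=\lceil100qs/\mu\rceil$.
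\item $P=P_0\sqcup\dots\sqcup P_{N-1}\sqcup P_*$ is an index set with $|P_i|=q$ and $|P_*|=2(r+Nq+2)+r$. For $k\in\mathbb Z^P$, $|k|=\sum|k_m|$, and the $e_m$ are the unit vectors.
\item $\upsilon\in(1,2)$ is transcendental, and $f_l=1/(\upsilon+l)$ for $0\le l\le N$. For $0\le i<N$, $\nu_i^*=f_{i+1}-f_i-1$ and $g_i=\sqrt{(i+1)(N-i)}$. The $\nu_i^*$ are linearly independent over $\mathbb Q$.
\item $a\to\infty$ is the large parameter. The symbols $\ls$, $O$, $o$ refer to it, and their constants may depend on everything that is independent of $a$.
\item $\e=a^{-\sigma}$, $\varrho=\e^{1/8}$, $\e_1=\e/\varrho$, $\gamma=a^{-14}\e^2$, $\eta=\e^q$.
\item $j=\lceil\eta^{-1/\mu}\rceil$, $\beta=\beta_0j^{1/2-s}$, $\rho=\eta\beta j^{-3/2}$.
\item $\LL$ denotes a power $\e^{-C}$ with an absolute constant $C$, which may increase finitely many times. We take $q$ larger than all these $C$, so that $\LL\le j^\mu$.
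\end{itemize}
Since $2\mu<s-2$, we have
\begin{equation}\label{scales}
\LL j\beta\ls\beta^{1/6},\quad \LL\beta^2=o(\rho),\quad \beta^3=o(\rho),\quad \varrho^r=o(\beta^{12}),\quad a/j\le\eta,\quad \gamma^{-1}\le j^{1/2}.
\end{equation}

For $X\in(\mathbb R\setminus0)^P$ put $X^{-1}=(1/X_m)_m$. For $A\subset P$ define $c(A)=1$ if $|A|=1$, and otherwise
\begin{equation}\label{rec}
c(A)=d_A\sum_{\{B,B'\}}c(B)c(B'),\qquad d_A=\Big(\sum_{m\in A}X_m\sum_{m\in A}X_m^{-1}-1\Big)^{-1}.
\end{equation}
The sum runs over the unordered partitions of $A$ into two nonempty sets.

\begin{lem}\label{generic}
There is $X\in(\mathbb R\setminus0)^P$ with $\sum_{m\in P_i}X_m=0$ and $c_i:=c(P_i)\neq0$ for $0\le i<N$, such that for $0<|k|\le2r$:
\begin{enumerate}
\item[(a)] $k\cdot X^{-1}\ne0$;
\item[(b)] $k\cdot X\ne0$, unless $k$ is an integer combination of the indicator vectors of $P_0,\dots,P_{N-1}$;
\item[(c)] $(k\cdot X)(k\cdot X^{-1})\ne1$, unless $k=\pm e_m$ for some $m$.
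\end{enumerate}
\end{lem}

\begin{proof}
Each condition requires a rational function on the space $V=\{\sum_{P_i}X_m=0\ \forall i\}$ to be nonzero. So it suffices to show that none of them vanishes identically. This is clear for (b). Since $q\ge3$, the forms $X_m$ are pairwise non-proportional on $V$. Hence $k\cdot X^{-1}$ has a pole on $\{X_m=0\}$ whenever $k_m\ne0$, which gives (a). If $(k\cdot X)(k\cdot X^{-1})\equiv1$, the nonzero linear form $k\cdot X$ is divisible by every $X_m$ with $k_m\ne0$, and this forces $k=\pm e_m$. This gives (c), and shows that $c(P_i)$ is well defined.

Let $F=\{1,\dots,q\}$ and $\sum_FX_m=0$, so that $d_F=-1$. We prove $c(F)\not\equiv0$ by induction on $q$. For $q=3$,
\[
d_{\{1,2\}}=\frac{X_1X_2}{X_1^2+X_1X_2+X_2^2}=\frac{-X_1X_2}{X_1X_2+X_2X_3+X_3X_1},
\]
and likewise for the other two pairs, so $c(F)=1$. For $q>3$ let $X_q\to0$, while $(X_1,\dots,X_{q-1})$ tends to a generic point of $\{X_1+\dots+X_{q-1}=0\}$. If $\{q\}\subsetneq A\subsetneq F$, then $d_A\to0$, and hence $c(A)\to0$. If $q\notin A$, then $c(A)$ has a finite limit. So only the partition with $B=\{q\}$ survives in \eqref{rec}, and $c(F)\to-c(F\setminus\{q\})\ne0$.
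\end{proof}

Put $k_i=\sum_{m\in P_i}\operatorname{sgn}(X_m)e_m$ and $\Lambda=\bigoplus_i\mathbb Zk_i$. From now on $X_m$ is replaced by $|X_m|$, and the $c_i$ keep their values. Then (a)--(c) still hold, with $\Lambda$ as the exceptional set in (b). Fix $\iota\in(0,\infty)^P$ such that
\begin{equation}\label{iota}
|c_i|\,\tau^{-3/2}(f_if_{i+1})^{1/2}\prod_{m\in P_i}(\iota_mX_m/\tau)^{1/2}=g_i\qquad(0\le i<N).
\end{equation}
For $p>0$ and $|n|\ne p$ define
\begin{equation}\label{G}
G(n,p)=\frac1{3+\tau^2(n^2+np+p^2)}-\frac1{3+\tau^2(n^2-np+p^2)},\qquad G(p,p)=\frac1{6+6\tau^2p^2}.
\end{equation}
For positive integers $p=(p_m)_{m\in P}$ let $\lambda_p=(\lambda_{p_m})_m$ and $\GG=(G(p_m,p_{m'}))$. If $p/a\to X^{-1}$, then $a^2\GG$ has a limit $\GG^\infty$ which depends only on $X$ and $\tau$. Apply Lemma \ref{DH} to the signed tuple of each $P_i$, with target $t_a=-\tau\e^2k_i\cdot\GG^\infty\iota$, and put $p_m=\lfloor a/X_m\rfloor$ on $P_*$. This gives tangential sites with
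\begin{equation}\label{sites}
p/a\to X^{-1},\qquad k_i\cdot(\lambda_p+a\e^2\GG\iota)=o(\e^2/a)\qquad(0\le i<N).
\end{equation}
By (b) we can fix a multiple $M=Ca$ such that, for $|k|\le r$,
\begin{equation}\label{M}
|k\cdot p|\le M/10,\qquad\text{and}\qquad |k\cdot\lambda_p|\ge10/(\tau M)\quad\text{if }k\notin\Lambda .
\end{equation}
The ladder sites are $j$ and
\[
j_0=\lfloor\upsilon j\rfloor,\qquad j_{i+1}=j_i+j+k_i\cdot p\quad(0\le i<N).
\]

The indices of a monomial $u_{n_1}\cdots u_{n_d}$ are called its \emph{legs}. A leg $n$ is \emph{tangential} if $|n|$ is one of the $p_m$, and \emph{normal} otherwise. A normal leg is a \emph{ladder} leg if $|n|$ is a ladder site, and \emph{passive} otherwise. The size of a leg always means $|n|$.

\section{Birkhoff normal form}

Put $z_n=u_n/\sqrt{|\lambda_n|}$ and $\|u\|^2=\sum|z_n|^2$; this norm is equivalent to that of $H^{1/2}$. The Poisson bracket is
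\[
\{F,F'\}=-\mi\sum_n\lambda_n\,\partial_{u_n}F\,\partial_{u_{-n}}F',
\]
and $\Phi_\chi$ is the time-one map of $\chi$, so that $F\circ\Phi_\chi=F+\{F,\chi\}+\cdots$. All our monomials conserve momentum: $n_1+\dots+n_d=0$. This has two consequences.

First, a homogeneous polynomial of degree $d$ with bounded coefficients is $O(\|u\|^d)$. To see this, apply $H^{1/2}\subset L^d$ to $\sum|u_n|e^{\mi\tau nx}$. Second, the contracted leg $n$ in a bracket is determined by the other legs. So each coefficient of $\{F,F'\}$ is a sum of boundedly many terms of size $|\lambda_n|$ times a coefficient of $F$ times a coefficient of $F'$.

We also need two identities from \cite[Section 9]{Y}, which are checked by direct calculation:
\begin{align}
\lambda_n+\lambda_{n'}-\lambda_{n+n'}&=\lambda_n\lambda_{n'}\lambda_{n+n'}\big(3+\tau^2(n^2+nn'+n'^2)\big),\label{three}\\
\sum_{i=1}^4\lambda_{n_i}&=\tau^3(n_1+n_2)(n_1+n_3)(n_2+n_3)\,\frac{3+\frac{\tau^2}2\sum n_i^2-\tau^4\prod n_i}{\prod(1+\tau^2n_i^2)}\quad\text{if }\sum n_i=0.\label{four}
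\end{align}

\begin{lem}\label{bnf}
There is a real analytic symplectic map $\Phi_0$ on a ball $\|u\|<ca^{-3}$ which commutes with translations, involves only the modes $|n|\le3M$, and satisfies $\|\Phi_0(u)-u\|\ls a^3\|u\|^2$. The Taylor polynomial $H'$ of degree $r$ of $H\circ\Phi_0$ has coefficients $O(a^{3(d-3)})$ in degree $d\ge3$. It contains none of the following monomials with all legs at most $3M$:
\begin{enumerate}
\item[(i)] cubic monomials;
\item[(ii)] quartic monomials with exactly two tangential legs $n_1,n_2$, where $n_1+n_2\ne0$;
\item[(iii)] monomials with exactly one normal leg.
\end{enumerate}
The part of $H'$ without normal legs is a polynomial $h$ in the actions $I_m=|u_{p_m}|^2/\lambda_{p_m}$. For normal $n$, let $\Omega_n(I)/\lambda_n$ be the part of the coefficient of $u_nu_{-n}$ that depends only on $I$. For $|I|\ls a\e^2$, the frequencies $\omega=\nabla h$ and $\Omega_n$ satisfy
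\begin{equation}\label{freq}
\begin{gathered}
\omega=\lambda_p+\GG I+O(a^9\e^4),\qquad\partial_I\omega=\GG+O(a^9\e^2),\\
\Omega_n=\lambda_n+\sum_mG(n,p_m)I_m+O(a^9\e^4)\qquad(|n|\le2M).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
We first check that $|\sum\lambda_{n_i}|\gs a^{-3}$ for (i)--(iii). For (i) this follows from \eqref{three}. For (ii) let $|n_3|\le|n_4|$. Then $|n_1+n_2|\gs a$ by (a), hence $|n_4|\gs a$, and the term $\prod n_i$ dominates the numerator in \eqref{four}. So the sum is $\gs a^{-2}/|n_3|\gs a^{-3}$. For (iii) the sum is $k\cdot\lambda_p-\lambda_{k\cdot p}$ with $k\ne0,\pm e_m$, and its size is $\gs1/a$ by (a) and (c).

Remove these monomials by maps $\Phi_{\chi_d}$, $d=3,\dots,r$. By induction the coefficients of degree $d$ are $O(a^{3(d-3)})$ for the Hamiltonian and $O(a^{3(d-2)})$ for $\chi_d$. This gives the bounds on $\Phi_0$. A monomial without normal legs has $k\cdot p=0$, hence $k=0$ by (a), and so depends only on $I$.

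The resonant quartic terms come from $\frac12\{H_3,\chi_3\}$, where $H_3=\la u^3\ra/6$. The triads with legs $(n,\pm p_m,-n\mp p_m)$ and their conjugates contribute
\[
\frac{\lambda_{n\pm p_m}}{\lambda_n\pm\lambda_{p_m}-\lambda_{n\pm p_m}}\,|u_n|^2|u_{p_m}|^2 .
\]
By \eqref{three} the sum over both signs is $G(n,p_m)|z_n|^2I_m$. In the same way $(p_m,p_m,-2p_m)$ gives $\frac12G(p_m,p_m)I_m^2$. The terms of degree at least six give the errors in \eqref{freq}.
\end{proof}

Fix $I=a\e^2(\iota+o(1))$ and put $u_{\pm p_m}=\sqrt{\lambda_{p_m}(I_m+y_m)}\,e^{\mp\mi\theta_m}$, so that $\dot\theta=\partial_yH'$ and $\dot y=-\partial_\theta H'$. From now on $z$ denotes the normal variables and $w$ the passive ones. Let
\[
U=\sum_kU_ke^{-\mi k\cdot\theta}e^{\mi\tau(k\cdot p)x}
\]
be the Taylor polynomial of degree $r-2$ of $\Phi_0$, evaluated at $y=0$, $z=0$. Note that $U_0=0$.

\begin{lem}\label{pattern}
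We have $\sum_k\varrho^{-|k|}|U_k|\ls\e_1$, $\ \sum_{k\in\Lambda}\varrho^{-|k|}|U_k|\ls\e_1^q$, and
\[
|U_{k_i}|\,(\lambda_j\lambda_{j_i}\lambda_{j_{i+1}})^{1/2}=(g_i+o(1))\,\eta j^{-3/2}.
\]
\end{lem}

\begin{proof}
The construction gives $U_k=O(a^{3(|k|-1)}\e^{|k|})$ and $U_{\pm e_m}=\sqrt{\lambda_{p_m}I_m}\,(1+o(1))$. This proves the first bound. It also proves the second one for the terms with $|k|\ge2q$, that is, for all $k\ne\pm k_i$.

The torus $y=0$, $z=0$ is invariant for $H'$. Hence $U$, with $\theta=\theta_0+\omega t$, solves \eqref{ham} up to $O(\e^{r/2})$. For $2\le|k|\le r$ this says
\begin{equation}\label{Ueq}
U_k=\frac{\lambda_{k\cdot p}}{k\cdot\omega-\lambda_{k\cdot p}}\cdot\frac12\sum_{k'+k''=k}U_{k'}U_{k''}+O(a\e^{r/2}).
\end{equation}
The first factor tends to $((k\cdot X)(k\cdot X^{-1})-1)^{-1}$, which is finite by (c). The sums $S_l=\sum_{|k|\ge l}|U_k|$ therefore satisfy $S_1\ls\e$ and $S_l\ls\sum_{0<l'<l}S_{l'}S_{l-l'}+a\e^{r/2}$. So $S_l\ls\e^l$ for $l\le q+2$.

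Let $k$ be the restriction of $k_i$ to a set $A\subset P_i$. The terms of \eqref{Ueq} with $|k'|+|k''|=|k|$ correspond to the partitions of $A$, and the others are $O(\e^{|k|+2})$. By induction on $|A|$ and \eqref{rec}, $U_k=(c(A)+o(1))\prod_{m\in A}\sqrt{\lambda_{p_m}I_m}$. Take $A=P_i$ and use \eqref{iota}.
\end{proof}

\paragraph{Norms and remainders.}
Give $y$ the weight $2$ and $z$ the weight $1$. For a polynomial $F=\sum_kF_k(y,z)e^{-\mi k\cdot\theta}$ of fixed weight, put
\[
|F|_\varrho=\sum_k\varrho^{-|k|}\sup_{|y|,\|z\|\le1}|F_k| .
\]
If $F$ does not depend on $y$, let $[F]$ be the same sum with the supremum of the coefficients of $F_k$ in the variables $u_n$. Then $|F|_\varrho\ls[F]$. Momentum conservation now reads $k\cdot p+\sum n_i=0$.

Let $\mathcal D_C=\{|\Im\theta|<C,\ |y|<C\beta^2,\ \|z\|<C\beta\}$. An analytic function is \emph{negligible} if it is $O(\beta^{12})$ on every $\mathcal D_C$. A real symplectic map is \emph{admissible} if it involves only modes $|n|\ls j$ and, on every $\mathcal D_C$, moves $\theta,y,z$ by $o(1)$, $o(\beta^2)$, $o(\beta)$. Composition with such a map preserves negligibility.

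If $F$ has weight $\ell$ and $|F|_\varrho\ls\beta^{-\ell}$, then its harmonics $|k|>r$ are negligible by \eqref{scales}. \emph{We move them to the remainder after every step.} Thus $|k|\le r$ in all the polynomials $K_\ell$, $Q$ below.

By Lemma \ref{bnf} and Cauchy's estimates, up to a constant and a negligible function,
\begin{equation}\label{K}
H\circ\Phi_0=K_2+K_3+\dots+K_{72},\qquad K_2=\omega\cdot y+D+Q,\qquad D=\sum_{n>0}\Omega_nz_nz_{-n}.
\end{equation}
Here $K_\ell$ has weight $\ell$, the polynomials $Q$ and $K_3$ do not depend on $y$, and $Q$ has no harmonic $k=0$. Moreover,
\begin{equation}\label{Kest}
[Q]\ls\e_1,\qquad[K_3]\ls1,\qquad|K_\ell|_\varrho\ls\LL,\qquad\Omega_n=\lambda_n(1+o(1))\ \text{ uniformly in }n.
\end{equation}
Let $v$ be the part of $u$ with $|n|>3M$. Since $\Phi_0$ does not involve $v$, the terms of $D$, $Q$, $K_3$ that contain no other normal variable are exactly
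\begin{equation}\label{high}
\tfrac12\la v^2\ra,\qquad\tfrac12\la Uv^2\ra,\qquad\tfrac16\la v^3\ra .
\end{equation}

The \emph{divisor} of a monomial with harmonic $k$ and normal legs $n_i$ is $\Delta=k\cdot\omega+\sum\Omega_{n_i}$. Given a combination $Z$ of monomials with $\Delta\ne0$, let $\chi_Z$ be obtained by multiplying each coefficient by $\mi/\Delta$. Then $\{\omega\cdot y+D,\chi_Z\}=-Z$, and $\chi_Z$ is real if $Z$ is.

\section{Verification of the Melnikov conditions}

\begin{lem}\label{mel}
There is a continuous map $[-1,1]^N\ni\zeta\mapsto I(\zeta)=a\e^2(\iota+o(1))$ such that
\begin{equation}\label{nu}
\nu_i:=k_i\cdot\omega=\frac{\nu_i^*+\zeta_i}{\tau j}\qquad(0\le i<N)
\end{equation}
and, for $|k|\le r$ and normal $n,n'$ with $|n|,|n'|\le2M$ and $n+n'\ne0$,
\begin{equation}\label{melnikov}
|k\cdot\omega+\Omega_n|\ge\gamma,\qquad|k\cdot\omega+\Omega_n+\Omega_{n'}|\ge\gamma .
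\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{indep}, $|\sum b_i\GG k_i|\gs a^{-2}|b|$. So the map $I\mapsto(k_i\cdot\GG I)_i$ has a right inverse of norm $O(a^2)$. By \eqref{sites}, the affine space $\mathcal A=\{I:k_i\cdot(\lambda_p+\GG I)=0\ \forall i\}$ contains a point $a\e^2(\iota+o(1))$. Let $\mathcal B$ be the ball of radius $\e^2$ in $\mathcal A$ around this point.

Replace $\omega,\Omega_n,\Omega_{n'}$ in one of the divisors \eqref{melnikov} by their affine parts in \eqref{freq}. Subtract any combination of the $\GG k_i$ from the gradient of this affine function. The components $m\in P_*\setminus\operatorname{supp}k$ of the result have the form $\sum_{l\in E}b_lG(l,p_m)$ of Lemma \ref{indep}, with $|b_{|n|}|\ge1$. So the gradient along $\mathcal A$ has length $\gs a^{-11}$. The affine function is therefore smaller than $2\gamma$ in modulus on a subset of $\mathcal B$ of relative measure $O(\gamma a^{11}\e^{-2})=O(a^{-3})$. There are $O(a^2)$ divisors, so at some $I^*\in\mathcal B$ all the affine functions have modulus at least $2\gamma$.

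Using the right inverse, \eqref{freq} and the contraction principle, we solve \eqref{nu} by a continuous $I(\zeta)=I^*+O(a^{11}\e^4)$. Since $|G(n,p_m)|\ls a^{-2}$, the true divisors at $I(\zeta)$ differ from the affine ones at $I^*$ by $O(a^9\e^4)=o(\gamma)$.
\end{proof}

\section{Solutions to the quadratic homological equations}

Let $S=-S$ be a finite set of normal modes, $\lambda_S=\max_S|\lambda_n|$, and let $Q^S$ be the part of $Q$ having a leg in $S$.

\begin{lem}\label{quad}
Let $\Pi$ be the projection onto a conjugation invariant set of quadratic monomials with $0<|k|\le r$, both legs in $S$, and $|\Delta|\ge\Delta_0$. Suppose that $\lambda_S[Q^S]=o(\Delta_0)$. Then there is a real $Z=\Pi Z$, depending continuously on the data, such that with $\chi=\chi_Z$,
\[
K_2\circ\Phi_\chi=K_2-Z+E,\qquad Z=\Pi(Q+E),\qquad[Z]\ls[Q^S],\qquad[E]\ls\lambda_S[\chi][Q^S].
\]
Thus the monomials selected by $\Pi$ are removed. The map $\Phi_\chi$ is admissible, and it preserves the form \eqref{K} and the bounds \eqref{Kest}.
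\end{lem}

\begin{proof}
Let $T=\{\cdot,\chi_Z\}$. On $y$-independent polynomials of fixed degree, $T$ has $[\cdot]$-norm $\ls\lambda_S[\chi_Z]\le\lambda_S[Z]/\Delta_0$. The Lie series gives the first identity with
\[
E=\sum_{l\ge1}\Big(\frac{T^lQ^S}{l!}-\frac{T^lZ}{(l+1)!}\Big).
\]
So $Z\mapsto\Pi(Q+E)$ is a contraction of the ball $[Z]\le2[Q^S]$.

We have $|\chi|_\varrho\ls\lambda_S[\chi]=o(1)$. Since $\chi$ does not depend on $y$, the operator $T$ preserves weights and takes no $\theta$-derivative of its argument. It therefore has norm $o(1)$ for $|\cdot|_\varrho$ as well. The flow fixes $\theta$, is linear in $z$, and changes $y$ by $o(\|z\|^2)$. The last assertions follow, once the harmonic $k=0$ of $E$, which is diagonal, is added to $D$.
\end{proof}

\paragraph{Step 1: the low modes.}
Take $S=\{|n|\le2M\}$, and let $\Pi$ select the monomials with $0<|k|\le r$ having a leg at most $M$. By \eqref{melnikov} we may take $\Delta_0=\gamma$. By (i) and (ii) of Lemma \ref{bnf}, $Q^S$ comes from terms of $H'$ of degree at least five. Hence $[Q^S]\ls a^6\e_1^3=o(\gamma)$, and Lemma \ref{quad} applies.

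The frequencies change by $o(\gamma)$, so \eqref{melnikov} holds with $\gamma/2$. The terms \eqref{high} do not change. Both legs of every monomial of the new $Q$ exceed $M$, so by \eqref{M} \emph{they have opposite signs}.

\paragraph{Step 2: the ladder modes.}
The \emph{ladder monomials} are
\[
\mm_i=e^{-\mi k_i\cdot\theta}u_ju_{j_i}u_{-j_{i+1}}\qquad(0\le i<N).
\]

\begin{lem}\label{ladder}
There are $\zeta=o(1)$ and an admissible map after which, in addition to the above:
\begin{enumerate}
\item[(1)] $Q$ has no ladder leg;
\item[(2)] every $\mm_i$ has divisor exactly $0$, and its coefficient in $K_3$ is $\Gamma_i=-U_{k_i}+o(\eta)$;
\item[(3)] the monomials of $Q$ and $K_3$ with $k\in\Lambda\setminus0$ and all legs larger than $3M$ have coefficients $O(\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\zeta_0\in(0,1)$ such that $\sum n_i(\nu_i^*+\zeta_i)\ne0$ for $|\zeta|\le\zeta_0$ and all integer vectors with $0<\sum|n_i|\le r$. Let $S$ consist of the modes within distance $M$ of a ladder leg. Let $\Pi$ select the monomials with $0<|k|\le r$ that have a ladder leg. Their divisors are $k\cdot\omega+O(a/j^2)$. By \eqref{M} and \eqref{nu}, these have size $\gs1/a$ if $k\notin\Lambda$, and $\gs1/j$ if $k\in\Lambda$. Also $\lambda_S\ls1/j$ and $[Q^S]\ls\e_1$. So Lemma \ref{quad} applies and gives (1).

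By \eqref{high} and Lemma \ref{pattern}, the part of $Z$ with $k\in\Lambda$ has norm $\ls\e_1^q+[E]$. Thus
\[
\lambda_S[\chi]\ls\e_1^q+[E]+(a/j)\e_1,\qquad[E]\ls\e_1\lambda_S[\chi].
\]
It follows that $\lambda_S[\chi]\ls\e_1^q$ and $[E]\ls\e_1^{q+1}$. A coefficient with $k\in\Lambda\setminus0$ is at most $\varrho^q$ times the norm, and $\varrho^q\e_1^q=\eta$. Together with \eqref{high} this proves (3).

The new frequencies of the ladder modes are continuous in $\zeta$ and equal $\lambda_n(1+o(1))$ uniformly. The equations $\nu_i=\Omega_{j_{i+1}}-\Omega_{j_i}-\Omega_j$ therefore say that $\zeta$ equals a continuous function of $\zeta$ which is $o(1)$. Brouwer's theorem gives a solution $\zeta=o(1)$.

It remains to compute $\Gamma_i$. The Lie terms of order two or more contribute $O(\varrho^q\e_1^{2q})=o(\eta)$. So $\Gamma_i$ is, up to $o(\eta)$, the coefficient of $\mm_i$ in $\{\frac16\la v^3\ra,\chi\}$. Let $n$ be a ladder leg and $n'=n+k_i\cdot p$. The coefficient of $e^{-\mi k_i\cdot\theta}u_nu_{-n'}$ in $Z$ is $U_{k_i}+O(\e_1\eta)$, and the divisor is $\nu_i(1+o(1))$. Hence $\{u_{n'},\chi\}$ contains the term
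\[
\frac{\lambda_n}{\nu_i}\,(U_{k_i}+o(\eta))\,e^{-\mi k_i\cdot\theta}u_n .
\]
Summing over the three legs $n$ of $\mm_i$ gives
\[
\Gamma_i=U_{k_i}\,\frac{\lambda_j+\lambda_{j_i}-\lambda_{j_{i+1}}}{\nu_i}+o(\eta)=-U_{k_i}+o(\eta).\qedhere
\]
\end{proof}

\section{Iterative Lemma}

From now on $K_2$ is fixed. A \emph{pair monomial} is a cubic monomial with one ladder leg and two passive legs of the same sign. By momentum conservation its larger passive leg is at least $j/3$. It is \emph{exceptional} if $k\in\Lambda\setminus0$ and both passive legs are at least $c_*j$. The small constant $c_*>0$ is fixed in the next proof.

A monomial with $|k|\le r$ and weight between $3$ and $72$ is \emph{removable} if it has exactly one passive leg, or if it is a pair monomial which is not exceptional.

\begin{lem}\label{div}
Let $n$ be the smallest passive leg of a removable monomial. Then $|n|\ls j$, and
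\[
|\Delta|\gs\gamma\ \text{ if }|n|\le M,\qquad|\Delta|\gs|\lambda_n|\ \text{ if }|n|>M,\qquad|\Delta|\gs1/a\ \text{ if }|n|>M,\ k\notin\Lambda .
\]
The only cubic monomials with $|k|\le r$ and three ladder legs are the $\mm_i$ and their conjugates.
\end{lem}

\begin{proof}
The bound $|n|\ls j$ follows from momentum conservation. All legs other than $n$ contribute $O(1/j)$ to $\Delta$. So the case $|n|\le M$ follows from \eqref{melnikov}, and the case $|n|>M$, $k\notin\Lambda$ from \eqref{M}.

Let $k=\sum n_ik_i\in\Lambda$. Then $k\cdot\omega=O(1/j)$. If $c_*$ is small, it follows that $|\Delta|\ge|\lambda_n|/2$ for $M<|n|<c_*j$. For $|n|\ge c_*j$ we must show $|\Delta|\gs1/j$. A removable pair monomial then has $k=0$, and the claim follows from $1/n+1/n'\ge4/(n+n')$ for $n,n'>0$.

Consider finally a monomial with a single passive leg, written $-n$. Let $\alpha$ be the number of its legs $j$ minus the number of its legs $-j$, and define $b_l$ in the same way for $j_l$. Put
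\[
b=\sum_lb_l,\qquad\alpha'=\alpha+\sum_llb_l,\qquad n_i'=n_i+\sum_{l>i}b_l .
\]
There are boundedly many choices of these integers; fix one. Since $j_l=j_0+lj+\sum_{i<l}k_i\cdot p$ and $f_l=f_0+l+\sum_{i<l}\nu_i^*$, we have
\[
n=bj_0+\alpha'j+\sum_in_i'\,k_i\cdot p,\qquad\tau j\Delta\longrightarrow\sum_in_i'\nu_i^*+\alpha'+bf_0-\frac1{b\upsilon+\alpha'}.
\]
Here $b\upsilon+\alpha'\ne0$ because $|n|\ge c_*j$. Suppose that the limit is zero. As $\upsilon$ is transcendental, it vanishes identically as a rational function of $\upsilon$.

If $b=0$, the absence of poles gives $n_i'=0$ for all $i$. Then $\alpha'=\pm1$ and $n=\pm j$. If $b\ne0$, the sum of the residues gives $b=1/b$, and after conjugation we may assume $b=1$. The pole at $-\alpha'$ must be cancelled, so $\alpha'=l\in\{0,\dots,N\}$. By the independence of the $\nu_i^*$, $n_i'=1$ for $i<l$ and $n_i'=0$ for $i\ge l$. Thus $n=j_l$. In both cases $n$ is not passive, which is a contradiction.

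Three ladder legs whose sum is $O(a)$ must be $\pm(j,j_i,-j_{i+1})$, because $\upsilon$ is irrational. Then $(k\mp k_i)\cdot p=0$, and $k=\pm k_i$ by Lemma \ref{generic}(a).
\end{proof}

\begin{lem}\label{iter}
For each $\ell_0=3,\dots,72$ there is an admissible map after which the Hamiltonian is $K_2+\dots+K_{72}$ plus a negligible function, with the same $K_2$ and with the following properties.
\begin{enumerate}
\item[(1)] $|K_3|_\varrho\ls\LL$, and $K_3$ is the sum of $\sum_i(\Gamma_i\mm_i+\mathrm{c.c.})$, of terms with one ladder leg and two passive legs of opposite signs, of exceptional monomials with coefficients $O(\eta)$, and of terms with three passive legs.
\item[(2)] For $4\le\ell\le\ell_0$, $K_\ell=K_\ell'+K_\ell''$. No monomial of $K'_\ell$ has exactly one passive leg, every monomial of $K_\ell''$ has three, and $|K_\ell'|_\varrho\ls\LL j^{\ell-4}$, $|K_\ell''|_\varrho\ls\LL j^{\ell-3}$.
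\item[(3)] For $\ell>\ell_0$, $|K_\ell|_\varrho\ls\LL j^{\ell-4}$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat the weights $\ell=3,4,\dots,72$ in turn. Let $\Pi$ project onto the removable monomials of weight $\ell$. Let $\{\cdot,\cdot\}'$ be the part of the bracket taken in the normal variables. The homological equation is
\begin{equation}\label{hom}
Z=\Pi\big(K_\ell+\{Q,\chi_Z\}'\big).
\end{equation}
Since $Q$ has only passive legs, $\{Q,\cdot\}'$ does not touch the factor of a monomial that contains $y$ and the ladder variables. We solve \eqref{hom} separately for each of the finitely many such factors, applying $[\cdot]$ to the remaining polynomial in $\theta$ and the passive $u_n$.

Let $n''$ be the leg of $\chi_Z$ contracted with $Q$; then $|n''|>M$. If the smallest passive leg of the monomial exceeds $M$, Lemma \ref{div} gives $|\lambda_{n''}|\ls|\Delta|$. Otherwise $n''$ is the larger passive leg of a pair monomial, and $|\lambda_{n''}|\ls1/j\ls\gamma\ls|\Delta|$. Therefore
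\[
[\{Q,\chi_Z\}']\ls[Q][Z]\ls\e_1[Z].
\]
So \eqref{hom} has a real solution with $[Z]\ls[\Pi K_\ell]$. Put $\chi=\chi_Z$. The map $\Phi_\chi$ leaves the lower weights unchanged and replaces $K_\ell$ by
\begin{equation}\label{new}
K_\ell-Z+\{Q,\chi\}'+\partial_\theta Q\cdot\partial_y\chi .
\end{equation}
This contains no removable monomial.

\emph{The case $\ell=3$.} Here $\chi$ does not depend on $y$, and the coefficients of $Z$ in the variables $u_n$ are $O(1)$. Hence those of $\chi$ are $O(j)$. Each monomial of $\chi$ has a ladder leg and one more leg $\gs j$, so its coefficient in the variables $z_n$ is $O(1)$. For fixed $k$ and fixed ladder leg, the other two legs determine each other. The Cauchy--Schwarz inequality gives $|\chi|_\varrho\ls1$. The $\Gamma_i$ do not change, since every monomial of $Z$ and of $\{Q,\chi\}'$ has a passive leg.

Consider an exceptional monomial, with harmonic $k$. Its coefficient in the old $K_3$ is $O(\eta)$ by Lemma \ref{ladder}(3). Its coefficient in $\{Q,\chi\}'$ is a sum of boundedly many terms of size $|\lambda_{n''}||Q_{k'}||Z_{k-k'}|/|\Delta|$, in which $k'\ne0$ and all legs are $\gs j$. If $k'\in\Lambda$, such a term is $O(\eta)$ by Lemma \ref{ladder}(3). If $k'\notin\Lambda$, then $k-k'\notin\Lambda$, so $|\Delta|\gs1/a$ and the term is $O(a/j)=O(\eta)$. With Lemma \ref{div} this proves (1).

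\emph{The case $\ell\ge4$.} Now $\Pi K_\ell$ consists of boundedly many monomials, each with one passive leg $|n|\ls j$. Keep the ladder factor in the variables $z$. Passing from $z_n$ to $u_n$ costs a factor $O(j^{1/2})$, so $[Z]\ls\LL j^{\ell-7/2}$ by (3). Lemma \ref{div} and \eqref{scales} give $|\lambda_n|^{1/2}/|\Delta|\ls j^{1/2}$. Hence
\begin{equation}\label{chi}
|\chi|_\varrho\ls\LL j^{\ell-3},
\end{equation}
which also holds for $\ell=3$. The last term of \eqref{new} has three passive legs; we call it $K_\ell''$. Up to harmonics $|k|>r$, the rest of \eqref{new} is the old $K_\ell$ without its terms linear in $w$. This is (2).

\emph{The higher weights.} The new terms of weight larger than $\ell$ are iterated brackets with $\chi$ of $\{K_2,\chi\}$ and of the $K_{\ell'}$, $\ell'\ge3$. Each of these polynomials, of weight $\ell'\ge3$, has norm $\ls\LL j^{\ell'-3}$. By \eqref{chi}, its bracket with $\chi$ has weight $\ell''=\ell+\ell'-2$ and norm $\ls\LL j^{\ell''-4}$. This gives (3).

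Also by \eqref{chi} and \eqref{scales}, $\Phi_\chi$ is admissible. Moreover $(K_2+\dots+K_{72})\circ\Phi_\chi$ is analytic and bounded for $|\Im\theta|<C$ and $|y|^{1/2},\|z\|<(\LL j)^{-1}$. Its terms of weight larger than $72$ are therefore $O((\LL j\beta)^{73})=O(\beta^{12})$ on $\mathcal D_C$.
\end{proof}

\section{Proof of the main Theorem}\label{s:proof}

{\bf Proof of Theorem \ref{main}.} Consider the model system for $A,\xi_0,\dots,\xi_N\in\mathbb C$,
\begin{equation}\label{toy}
\xi_l'=g_{l-1}A\xi_{l-1}-g_l\bar A\xi_{l+1},\qquad A'=-\sum_{i=0}^{N-1}g_i\bar\xi_i\xi_{i+1},
\end{equation}
where $g_{-1}=g_N=0$. Differentiation shows that it has the solution
\begin{equation}\label{sol}
\xi_l=\binom Nl^{1/2}\cos^{N-l}\varphi\,\sin^l\varphi,\qquad A=\varphi'=\sqrt{2N-N\sin^2\varphi},\qquad\varphi(0)=0.
\end{equation}
It starts at $A=\sqrt{2N}$, $\xi=(1,0,\dots,0)$. At some time $t_*=t_*(N)$ we have $\varphi=\pi/2$, and then $\xi=(0,\dots,0,1)$. Put $t_1=t_*/\rho$.

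We work in the coordinates of Lemma \ref{iter} with $\ell_0=72$. Choose phases $\phi_0,\dots,\phi_N$ such that $\Gamma_ie^{\mi(\phi_i-\phi_{i+1})}=\mi|\Gamma_i|$, and write
\[
z_j=\beta Ae^{-\mi\Omega_jt},\qquad z_{j_l}=\beta\xi_le^{\mi\phi_l-\mi\Omega_{j_l}t}.
\]
Take the real solution with $\theta=0$, $y=0$, $w=0$ at $t=0$, and with the initial values of \eqref{sol} for $(A,\xi)$. Consider the largest interval $[0,t']\subset[0,t_1]$ on which
\begin{equation}\label{boot}
\|w\|\le\beta^6,\qquad|y|\le C_1\beta^2,\qquad|(A,\xi)(t)-(A,\xi)_{\rm model}(\rho t)|\le1.
\end{equation}
The constant $C_1$ is fixed below. On this interval the solution lies in some $\mathcal D_C$, and we use Cauchy's estimates on $\mathcal D_{2C}$. There $\sum_{\ell\ge4}K_\ell'=O(\LL\beta^4)$, and all terms of the Hamiltonian are $O(1)$.

\emph{The passive modes.} The function $\|w\|^2$ Poisson commutes with every monomial that has as many positive as negative passive legs. In particular it commutes with $K_2$ and with the first two kinds of terms in Lemma \ref{iter}(1). The other terms contribute to $\frac d{dt}\|w\|^2$ as follows.
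\begin{itemize}
\item The exceptional monomials have coefficients $O(\eta j^{-3/2})$ in the variables $z_n$. By the Cauchy--Schwarz inequality they contribute $O(\rho\|w\|^2)$.
\item The $K_\ell'$ have no terms linear in $w$, and contribute $O(\LL\beta^2\|w\|^2)$.
\item The terms with three passive legs in $K_3$ and in the $K_\ell''$ contribute $O(\beta^{-3}\|w\|^3)$.
\item The negligible remainder contributes $O(\beta^{11}\|w\|)$.
\end{itemize}
By \eqref{scales} and \eqref{boot}, $\frac d{dt}\|w\|^2\ls\rho\|w\|^2+\beta^{11}\|w\|$. Gronwall's inequality on a time interval of length at most $t_*/\rho$ gives $\|w\|\ls\beta^{11}/\rho\le\beta^8$.

\emph{The tangential modes.} The terms with two or more passive legs are $O(\|w\|^2/\beta^2)$. So they contribute $O(\beta^8)$ to $\dot\theta$, $O(\beta^{10})$ to $\dot y$, and $O(\beta^9)$ to the equations of the ladder modes. The negligible remainder contributes less. Hence
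\[
\dot\theta-\omega=O(\LL\beta^2+\beta^8)=o(\rho),\qquad|\dot y|\le C_2\rho\beta^2+O(\LL\beta^4+\beta^{10}).
\]
The constant $C_2$ comes from the terms $\Gamma_i\mm_i$ and does not depend on $C_1$. Take $C_1=2C_2t_*+1$. Then $|y|<C_1\beta^2$ and $\theta=\omega t+o(1)$ on $[0,t']$.

\emph{The ladder.} The $\mm_i$ have divisor zero. By Lemmas \ref{pattern} and \ref{ladder},
\[
\beta|\Gamma_i|(\lambda_j\lambda_{j_i}\lambda_{j_{i+1}})^{1/2}=\rho\,(g_i+o(1)).
\]
Apart from $D$ and these monomials, the Hamiltonian contributes $O(\LL\beta^3+\beta^9)=o(\rho\beta)$ to $\dot z_j$ and $\dot z_{j_l}$. So, as a function of $\rho t$, $(A,\xi)$ solves \eqref{toy} up to an error $o(1)$. By Gronwall's inequality it stays within $o(1)$ of \eqref{sol}.

All three inequalities in \eqref{boot} are thus strict. Therefore $t'=t_1$ and $|z_{j_N}(t_1)|=\beta(1+o(1))$.

\emph{Return to the original variables.} We obtain a solution $u$ of \eqref{ham} in $H^{1/2}$, where the vector field is polynomial and solutions are unique. All the transformations involve only modes $|n|\ls j$, so $u(0)$ is a trigonometric polynomial.

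The admissible maps change $z$ by $o(\beta)$. On the modes $|n|\ls j$ this is $o(\beta j^{s-1/2})=o(1)$ in $H^s$. The map $\Phi_0$ acts on the modes $|n|\le3M$, where $\|u\|\ls a^{1/2}\e$. These modes therefore have $H^s$ norm $O(a^s\e)=o(1)$. Consequently
\[
\|u(0)\|_{H^s}^2=\frac{2\beta_0^2}\tau\big(2N+\upsilon^{2s-1}\big)+o(1),
\]
\[
\|u(t_1)\|_{H^s}^2\ge2j_N^{2s}|u_{j_N}(t_1)|^2=\frac{2\beta_0^2}\tau(\upsilon+N)^{2s-1}+o(1).
\]
The ratio of the two main terms tends to infinity with $N$. Choose $N$ so that it exceeds $\mathcal K^2/\delta^2$. Then choose $\beta_0$ so that the first main term is smaller than $\delta^2$ and the second is larger than $\mathcal K^2$. Finally take $a$ large. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor1}.} If $v$ solves \eqref{bbm}, then so does $c+(1+c)v((1+c)t,x)$. For $c<-1$, first replace $v$ by the solution $v(-t,-x)$. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor2}.} Such a functional would bound, uniformly in time, all the solutions starting in some ball around $0$. \qed

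\section{Final Remark}

The growth takes place at wave numbers of order $j$ and needs a time $t_1\asymp j^{s+1+\mu}$. The $H^1$ norm stays small throughout. By continuity of the flow, the data with the properties in Theorem \ref{main} form an open subset of $H^s$.

The restriction $s>2$ enters through $\LL\beta^2=o(\rho)$. Each step up the ladder changes the tangential actions by $O(\beta^2)$, and the resulting shift of the frequencies must be smaller than the rate $\rho$ of the transfer. We do not know what happens for $1<s\le2$. As in \cite{CKSTT}, the solution depends on $\mathcal K$. We do not prove that a single small solution is unbounded, nor that a fixed torus of \cite{Y} is Lyapunov unstable.

\section{Appendices}

We use van der Corput's estimate \cite[Theorems 5.9, 5.11, 5.13]{T}. If $l\ge2$, $f$ is real and $|f^{(l)}|\asymp\Theta$ on an interval of length $\asymp a$, then the sum over the integers of this interval satisfies
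\begin{equation}\label{vdc}
a^{-1}\Big|\sum_ne^{\mi f(n)}\Big|\ls\Theta^{1/(2^l-2)}+a^{-4/2^l}\,\Theta^{-1/(2^l-2)}.
\end{equation}

\begin{lem}\label{DH}
For every $\vartheta\ge1$ there is $q_0$ with the following property. Let $q\ge q_0$, let $X_1,\dots,X_q$ be nonzero reals with sum zero, and let $t_a\to0$. Then for all large $a$ there are integers $p_m$ with $p_m/a\to1/X_m$ and
\[
\Big|\tau a\sum_m\lambda_{p_m}-t_a\Big|\le a^{-\vartheta}.
\]
\end{lem}

\begin{proof}
By a diagonal argument it suffices to find $p_m\in aJ_m$, where $J_m\not\ni0$ is an arbitrary fixed closed interval centered at $1/X_m$. Take the $p_m$ independent and uniform on $\mathbb Z\cap aJ_m$. Let $\psi$ be the characteristic function of $Y=\tau a\sum\lambda_{p_m}$. With $h=a^{-\vartheta}$,
\begin{equation}\label{fejer}
\frac1h\,\mathbb E\Big(1-\frac{|Y-t_a|}h\Big)_+=\frac1{2\pi}\int\psi(t)e^{-\mi tt_a}\Big(\frac{\sin(ht/2)}{ht/2}\Big)^2dt .
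\end{equation}
We show that this has a positive limit.

Let $\psi_\infty$ be the characteristic function of $\sum1/x_m$, where the $x_m$ are independent and uniform on $J_m$. Then $\psi_\infty(t)=O(|t|^{-q})$. This sum has a continuous density, which is positive at $\sum X_m=0$. Comparing sums with integrals gives $\psi-\psi_\infty=O((1+|t|)/a)$. So the range $|t|\le a^{1/4}$ contributes to \eqref{fejer} an amount that tends to the value of this density at $0$.

Let $|t|=a^b$ with $\frac14\le b\le3\vartheta$. On $aJ_m$, the function $f(n)=t\tau a\lambda_n=t\tau a\,\Re(\tau n+\mi)^{-1}$ has $|f^{(l)}|\asymp a^{b-l}$. Take $l=2$ if $b\le\frac12$. Otherwise take $l=\lceil b+\frac12\rceil$, so that $-\frac32<b-l\le-\frac12$. In both cases \eqref{vdc} is $O(a^{-\kappa})$ with $\kappa=\kappa(\vartheta)>0$. So $\psi(t)=O(a^{-q\kappa})$, and this range contributes $o(1)$ once $q\kappa>3\vartheta$.

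The range $|t|>a^{3\vartheta}$ contributes $O(h^{-2}a^{-3\vartheta})=o(1)$.
\end{proof}

\begin{lem}\label{indep}
Let $E\subset[1,2M]$ be a set of at most $r+Nq+2$ integers. Suppose that at most two of them are not tangential sites, and that at most $r$ of them are sites $p_m$ with $m\in P_*$. Then for all real $(b_n)_{n\in E}$,
\[
\max_{m\in P_*,\ p_m\notin E}\Big|\sum_{n\in E}b_nG(n,p_m)\Big|\gs a^{-11}\max_n|b_n| .
\]
If all elements of $E$ are tangential sites, then $a^{-11}$ may be replaced by $a^{-2}$.
\end{lem}

\begin{proof}
By \eqref{G}, $G(n,p)=-2\tau^2np/R_n(p^2)$, where
\[
R_n(T)=\big(3+\tau^2(n^2+T)\big)^2-\tau^4n^2T=\tau^4(T-T_n)(T-\bar T_n),\qquad|T_n|=n^2+3/\tau^2.
\]
The roots are conjugate because the discriminant is negative. Hence $|R_{n'}(T_n)|\ge\tau^4(n^2-n'^2)^2$. Put
\[
F(T)=\sum_{n\in E}b_n\,n\prod_{n'\in E\setminus\{n\}}R_{n'}(T),\qquad\text{so that}\qquad\sum_{n\in E}b_nG(n,p)=\frac{-2\tau^2p\,F(p^2)}{\prod_{n\in E}R_n(p^2)}.
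\]
The degree of $F$ is less than $2|E|$, and at least $2|E|$ sites $p_m$ are available in the maximum. The numbers $p_m^2/a^2$ have distinct limits by Lemma \ref{generic}(a). Lagrange interpolation therefore gives $|F(T_n)|\ls\max_m|F(p_m^2)|$.

The tangential sites are $\gs a$, and their mutual distances are $\gs a$. So for each $n\in E$, all but at most two of the $n'\in E\setminus\{n\}$ satisfy $|n^2-n'^2|\gs a^2$, and the others satisfy $|n^2-n'^2|\ge1$. Thus $|F(T_n)|\gs|b_n|a^{4|E|-12}$. If $E$ contains only tangential sites, then $|F(T_n)|\gs|b_n|a^{4|E|-3}$. Since $p_m\gs a$ and $R_n(p_m^2)\ls a^4$, both bounds follow.
\end{proof}

\end{document}
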